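\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\bP}{\mathbf P}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\bH}{\mathbf H}
\newcommand{\bE}{\mathbf E}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\ham}{\operatorname{ham}}
\newcommand{\eps}{\varepsilon}

\title{The Lorentz mirror walk in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the Lorentz mirror model each site of $\Z^d$ carries, with probability $p$, a mirror that pairs its edges uniformly at random, and a light ray follows these pairings. A well-known conjecture says that some rays are infinite when $d\ge3$ and $p$ is small. We prove this for all $d\ge d_0$, where $d_0$ is an absolute constant, and in fact for every $p\in(0,1]$. We also show that an infinite ray has Brownian motion as its scaling limit.

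The ray is treated as a ``conservative random walk'' with memory. The earlier results for this model in high dimensions were confined to finite time scales.
\end{abstract}

\noindent\textbf{Keywords:} Lorentz mirror model, conservative random walk, delocalization, transience, anti-concentration, Invariance Principle.

\noindent\textbf{MSC:} 60K37, 60G50, 60F17, 82C41.

\tableofcontents

\section{Introduction}

The subject of this paper is a deterministic motion among randomly placed mirrors. As long as it does not come back to a site it has seen, this motion is a persistent random walk of the kind studied by Engl\"ander and Volkov \cite{EV}. We show that their method of proving transience can be made to survive the returns.

Throughout, $\mathsf{Geom}(p)$ is the geometric law on $\{1,2,\dots\}$ with mean $1/p$, logarithms are natural, and $\ham(x,y)$ is the number of coordinates in which $x,y\in\Z^d$ differ.

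\subsection{The mirror model}

Let $p\in(0,1]$. Each site of $\Z^d$ is, independently, a \emph{mirror} with probability $p$, and \emph{empty} otherwise. At a mirror, the $2d$ incident edges are paired by a uniformly chosen perfect matching. At an empty site, each edge is paired with the opposite one. We write $\PP$ for the law of this environment.

\begin{definition}[Ray]
The \emph{ray} from a directed edge $(X_0,X_1)$ is the path $X_0,X_1,X_2,\dots$ which leaves each site along the partner of the edge by which it arrived. It is \emph{closed} if it is periodic, and \emph{open} otherwise.
\end{definition}

The pairings split the edges of $\Z^d$ into closed trails and doubly infinite trails, and a ray follows one of them. In particular, an open ray uses no edge twice, and so it tends to infinity.

\subsection{The ray as a ``conservative random walk'' with memory}\label{sub:memory}

We observe the ray at mirrors only. Let $\bP$ be the law of the ray from the origin, when the origin is conditioned to be a mirror and the first edge is uniform. Let $S_0=0,S_1,S_2,\dots$ be the successive mirrors on the ray. The $k$th \emph{leg} is the lattice segment $[S_{k-1},S_k]$. Let $\tau\le\infty$ be the number of legs in one period; the first $\tau$ legs are edge-disjoint. Two legs \emph{meet} if they share a site. We shall often use that
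\begin{equation}\label{eq:meet}
\text{if two legs meet, then }\ham(x,y)\le2\text{ for every $x$ on one and $y$ on the other.}
\end{equation}

Passing from one leg to the next is a bijection on the directed edges that start at mirrors, and it commutes with translations. Hence, under $\bP$, the increments $Y_k=S_k-S_{k-1}$ form a stationary sequence, and $\tau$ is invariant under the shift. Note also that until a ray first returns to its starting site, it does not depend on the state of that site. Up to this time, $\PP$ and $\bP$ give the same law to a ray with a given first edge.

A \emph{route} is a finite sequence of consecutive legs, considered up to translation. The \emph{weight} of a route $\gamma$ with $k$ legs is
\[
w(\gamma)=\bP(\tau\ge k,\ (S_0,\dots,S_k)=\gamma).
\]
For an edge-disjoint $\gamma$, the number $2dp\,w(\gamma)$ is the $\PP$-probability that the ends of its legs are mirrors, the interior sites of its legs are empty, and consecutive legs are paired. Thus reversing a route does not change its weight.

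The weights are generated by the following rule. Given the first $k\ge1$ legs, pick uniformly one of the edges at $S_k$, other than the arrival edge, that have not been paired at an earlier passage. If this is the very first edge of the route, the process is killed, and $\tau=k$. Otherwise go straight along the chosen edge, crossing the sites known to be empty, stopping at a known mirror, and stopping at each unknown site with probability $p$. We write $\F_k$ for the history of the first $k$ legs of this killed process.

In unexplored territory the legs have independent $\mathsf{Geom}(p)$ lengths. There the ray is the time-homogeneous conservative random walk of \cite{EV}, except that it cannot reverse its direction.

\begin{definition}[Finite memory]
Let $\bP_t$ be the law of the killed process obtained by applying the above rule to the last $t$ legs, as if they were the whole past. A route is \emph{$t$-local} if no two of its legs with indices differing by $t$ or more meet.
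\end{definition}

The probability of a new leg depends only on those remembered legs that it meets. This has two consequences.
\begin{itemize}
\item[(M1)] $\bP_t$ and $\bP$ give the same probability to each $t$-local route.
\item[(M2)] Under $\bP$ or $\bP_t$, suppose that the remembered route visits its endpoint only once. Let $z$ be a route which starts at this endpoint and afterwards avoids the remembered legs. In the case of $\bP_t$, assume also that $z$ is $t$-local. Then $z$ comes next with conditional probability $\frac{2d}{2d-1}w(z)$.
\end{itemize}
Our estimates concern the two quantities
\[
q_n=\sup_{z\in\Z^d}\bP\big(\tau\ge n,\ \ham(S_n,z)\le2\big),\qquad
\rho_n=\bP(\tau\ge n,\ \text{leg $n$ meets leg }1).
\]
By \eqref{eq:meet}, $\rho_n\le q_{n-1}$. Clearly, $\bP(\tau=n)\le\rho_n$.

\subsection{Background from the literature}

The mirror model is a lattice version of the Lorentz gas. Its planar form, with two diagonal mirrors, is due to Ruijgrok and Cohen \cite{RC}. There all rays are closed when $p=1$, by a comparison with critical percolation, and the same is expected for every $p>0$; see \cite{Gr}. In the 1990s, Grimmett, Menshikov and Volkov \cite{GMV} studied non-localization in ``random labyrinths''. These contain a positive density of sites at which the particle chooses its direction afresh on every visit, so the motion is no longer deterministic.

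Later, Kozma and Sidoravicius \cite{KS} showed that a planar ray reaches distance $n$ with probability at least $1/(2n+1)$. Lefevere \cite{Le} derived Fick's law in high dimensions for a different lattice Lorentz gas. In the continuum, Lutsko and T\'oth \cite{LT} proved an invariance principle in a joint limit of low density and long time.

The closest earlier work is that of Elboim, Gloria and Hern\'andez \cite{EGH}. They record the folklore conjecture that open rays exist for $d\ge3$ and small $p$. For $d\ge4$ they prove that the ray is diffusive, and does not close, on all time scales polynomial in $1/p$. As far as we know, the existence of open rays has not been established for any $d$ and any $p>0$.

Inductions on the time scale have been successful for two other walks with memory: by Elboim and Sly \cite{ES} for the interchange process, and by Elboim and Kozma \cite{EK} for the once-reinforced walk. From this line of work we borrow the idea of restarting the walk at ``relaxed'' times, and from \cite{EK} the use of capacity to find such times.

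Our source of randomness is the one in \cite{EV}. Once the lengths of the runs are frozen, their directions are independent and symmetric, so the characteristic function is a product of cosines. For the ray this independence holds only at special places, and only if the memory is finite. The main new step, which removes the latter restriction, is to restart a closed ray at one of its own shorter loops.

\subsection{Outline}

Section \ref{sec:easy} treats two regimes where a direct argument is available. In Section \ref{sec:trans} we prove that open rays exist for $d\ge d_0$ and all $p$ (Theorem \ref{thm:main}), and in Section \ref{sec:scaling} we find their scaling limit (Theorem \ref{thm:clt}). The constant $d_0$ is enormous, and the conjecture remains open for $3\le d<d_0$. This and other questions are listed in Section \ref{sec:open}. Two elementary lemmas are deferred to the Appendix.

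\section{Two easy regimes; many directions and few mirrors}\label{sec:easy}

The first lemma is useful when $d$ is large compared with $\log n$.

\begin{lemma}[Many directions]\label{lem:dir}
For $d\ge10$ and $n\ge1$ we have $q_n\le4(3/4)^n+42\,n^22^{-d/16}$.
\end{lemma}

\begin{proof}
Let $\sigma$ be the first $k$ such that $S_k$ occurs at least $d/2$ times among $S_0,\dots,S_k$. For $k<\sigma$ the edge leaving $S_k$ is chosen among at least $d$ edges, so each axis has probability at most $2/d$.

Fix $z$, and put $H_k=\ham(S_k,z)$ and $F_k=2^{-H_k}\mathbf 1_{\{k\le\sigma\wedge\tau\}}$. Always $H_{k+1}\ge H_k-1$. Moreover, $H_{k+1}=H_k+1$ unless the chosen axis is one of the $H_k$ coordinates in which $S_k$ and $z$ differ. When $H_k\le d/16$, the latter has probability at most $1/8$. Hence $\bE(F_{k+1}\mid\F_k)\le\frac34F_k+2^{1-d/16}$, and
\begin{equation}\label{eq:F}
\bE(F_{k+j}\mid\F_k)\le(3/4)^j+8\cdot2^{-d/16}.
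\end{equation}
Here $z$ may be $\F_k$-measurable. If $\sigma\le n\wedge\tau$, then $S_\sigma=S_k$ for some $k\le\sigma-(d/2-1)$. By \eqref{eq:F} with $z=S_k$, this has probability at most $10n^22^{-d/16}$. On the remaining event, $\tau\ge n$ and $H_n\le2$ imply $F_n\ge1/4$. We conclude by \eqref{eq:F} with $k=0$.
\end{proof}

The second lemma is useful when $p$ is smaller than a negative power of $n$. It will be important that the bound in (ii) is quadratic in $p$.

\begin{lemma}[Few mirrors]\label{lem:few}
Let $d\ge10$.
\begin{itemize}
\item[(i)] The probability that $S_0,\dots,S_n$ are not all distinct is at most $n^2p$.
\item[(ii)] If $n\ge1000d$, then $\rho_n\le n^4p^2+e^{-cn}$ for an absolute constant $c>0$.
\end{itemize}
\end{lemma}

\begin{proof}
Consider a leg $k\le n\wedge\tau$, along axis $i$. Call it a \emph{revisit} if $S_k\in\{S_0,\dots,S_{k-1}\}$. Call it a \emph{coincidence} if $S_k$ is a new mirror whose $i$th coordinate equals that of one of $S_0,\dots,S_{k-1}$. Otherwise call it \emph{fresh}. Given the past, a leg is a coincidence with probability at most $np$. So there is a coincidence with probability at most $n^2p$, and there are two with probability at most $n^4p^2$.

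Fix an axis-parallel line $\lambda$ and a time. Form the graph whose vertices are the mirrors found on $\lambda$ so far, and whose edges are the legs contained in $\lambda$. Since the legs are edge-disjoint, this graph is a forest. Each vertex except the first was discovered either by a leg in $\lambda$, or by a transversal leg, and in the second case that leg was a coincidence. Counting edges, we see that
\begin{equation}\label{eq:forest}
\#\{\text{revisits contained in }\lambda\}\le\#\{\text{coincidences ending on }\lambda\}.
\end{equation}
In particular, no revisit precedes the first coincidence. This proves (i).

For (ii), group the legs $1,\dots,n-1$ into $\lfloor(n-1)/5\rfloor$ blocks of five. Say that a leg is \emph{acceptable} if it comes after the killing time, or directly follows a revisit, or has an axis different from those of the earlier legs of its block. Given the past, each leg is acceptable with probability at least $1-8/(2d-1)\ge1/2$. Hence, outside an event of probability $e^{-cn}$, more than $d+1$ blocks consist of acceptable legs.

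Assume this, and assume that $\tau\ge n$ and that there is at most one coincidence. Denote its endpoint, if it exists, by $x^*$. By \eqref{eq:forest} there are at most $d$ revisits, each contained in a line through $x^*$. So some block consists of five fresh legs along distinct axes. There are two cases.

If no coincidence comes after this block, then at its end five coordinates of the position differ both from $0$ and from those of $x^*$. No revisit can start at such a position, and a fresh leg preserves this property. Thus $\ham(S_{n-1},0)\ge5$.

If the coincidence comes after the block, then $\ham(x^*,0)\ge4$. Every revisit then ends at a site with at least three nonzero coordinates, and a fresh leg never creates a zero coordinate. Thus $\ham(S_{n-1},0)\ge3$.

In both cases, by \eqref{eq:meet}, leg $n$ does not meet leg $1$.
\end{proof}

\section{Transience in high dimensions}\label{sec:trans}

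\begin{theorem}[Existence of open rays]\label{thm:main}
There is an absolute constant $d_0$ with the following property. For all $d\ge d_0$ and $p\in(0,1]$, the ray from a given edge satisfies
\[
\PP\big(X_s\ne X_0\text{ for all }s\ge1\big)\ge1-\min(p,1/d)^{0.99}.
\]
On this event $|X_s|\to\infty$. In particular, open rays exist almost surely.
\end{theorem}

The theorem rests on a pair of estimates that will be proved together by induction.

\begin{proposition}[Polynomial bounds]\label{prop:main}
There are absolute constants $n_1$ and $d_0$ such that, for all $d\ge d_0$, $p\in(0,1]$ and $n\ge n_1$,
\begin{equation}\label{eq:hyp}
q_n\le n^{-890}\qquad\text{and}\qquad\rho_n\le n^{-1000}.
\end{equation}
\end{proposition}

We first derive the theorem from the proposition.

\begin{proof}[Proof of Theorem \ref{thm:main}]
The event does not depend on the state of $X_0$, so we may work under $\bP$. As long as the legs have distinct axes, each of them ends at a new mirror. Therefore
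\begin{equation}\label{eq:axes}
\bP(\text{two of the first $J$ legs have the same axis})\le\sum_{k=1}^{J}\frac{2(k-1)}{2d-1}\le\frac{J^2}d .
\end{equation}
Let $\eps=\min(p,1/d)$ and $J=\lceil\eps^{-1/1000}\rceil$. By increasing $d_0$ we may assume that $J\ge n_1$. By \eqref{eq:axes} and Lemma \ref{lem:few}(i), a return within $J$ legs has probability at most $J^2\eps$. A later first return has probability at most $\sum_{n>J}\rho_n\le J^{-999}$. The sum of the two bounds is at most $\eps^{0.99}$ when $d_0$ is large. A ray that never returns is open, and the last assertion follows from the ergodicity of $\PP$.
\end{proof}

\subsection{Preparation: scales and switches}

Put $D=2\cdot10^5$. Fix $n_1$ so large that Lemma \ref{lem:dir} implies \eqref{eq:hyp} whenever $n\ge n_1$ and $d\ge\log^2n$, and that
\begin{equation}\label{eq:n1}
2^{D+1}\sum_{j\ge n_1}(j+D+1)\,j^{-890}\le10^{-5}.
\end{equation}
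The constant $d_0$ is chosen last. Lemmas \ref{lem:switch}--\ref{lem:close} are proved under the assumption
\begin{equation}\tag{A$_n$}\label{eq:A}
d_0\le d\le\log^3n,\quad\text{and \eqref{eq:hyp} holds for all indices in }[n_1,n).
\end{equation}
Under \eqref{eq:A}, a large $d_0$ forces $n$ to be large, and $d=n^{o(1)}$. All the asymptotic statements in this section are uniform in $d$ and $p$. We set
\[
t=\lceil n^{0.9}\rceil,\qquad\Lambda=\lceil\log^2n\rceil,
\]
and ``local'' will mean $t$-local.

\begin{definition}[Switch]
Take a route of $2t+D$ legs whose middle $D$ legs have distinct axes. Its $2^D$ \emph{variants} are obtained by changing the signs of some of the $D$ middle increments. The route is a \emph{switch} if, in every variant, both ends of the middle part are cut points. Here a \emph{cut point} is a site that is visited once, such that the parts of the route before and after it have no other site in common.
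\end{definition}

\begin{lemma}[Switches are typical]\label{lem:switch}
Assume \eqref{eq:A}. The switches have total weight at least $1-10^{-4}$. Moreover, with probability at least $1-10^{-4}$, the first $n$ legs of two independent rays with law $\bP$ do not return to the origin, and have no other site in common.
\end{lemma}

\begin{proof}
Take independent routes $Z^-,Z^0,Z^+$ with law $\bP$, having $t$, $D$ and $t$ legs. Glue together the reversal of $Z^-$, then $Z^0$, then $Z^+$. By (M2) and the invariance of weights under reversal, the weight of any switch is at least the product of the weights of its three pieces. So it is enough to bound the probability that one of the three routes is killed, or that the glued route is not a switch.

As in \eqref{eq:axes}, the first $n_1$ legs of $Z^\pm$ and the legs of $Z^0$ all have distinct axes, except with probability $(2n_1+D)^2/d\le10^{-5}$. In that case these legs form a self-avoiding path in every variant. A failure then requires, for some variant and some $j\ge n_1$, that leg $j+1$ of one of $Z^\pm$ exists and meets either a middle leg, or one of the first $j+1$ legs of the other route. This covers killing too, since a killed route returns to its start. By \eqref{eq:meet} and independence, each such event has probability at most $(j+D+1)q_j$. By \eqref{eq:n1}, their total probability is at most $10^{-5}$.

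The second assertion is proved in the same way, with the middle piece omitted.
\end{proof}

\subsection{Escaping from the past}

Let $\G$ be any set of routes with a common number of legs, at most $2t+D$, and with total weight at least $0.99$. In this section $\G$ will be the set of switches, and another choice will appear in Section \ref{sec:scaling}. Call a route of $3t$ legs \emph{good} if it is local, and at least $t/2$ of its sub-routes of consecutive legs belong to $\G$.

For a finite $A\subset\Z^d$ and $y\in A$, let $e(y,A)$ be the total weight of the good routes which start at $y$ and afterwards avoid $A$. This is a decreasing function of $A$. For a given $y$ it may vanish, but its average over $y$ cannot be very small.

\begin{lemma}[Capacity]\label{lem:cap}
Assume \eqref{eq:A}. If $A$ is the union of at most $n$ legs, then
\[
\sum_{y\in A}e(y,A)\ge n^{-0.01}|A|.
\]
\end{lemma}

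\begin{proof}
Call a directed edge $(y,y+v)$ an \emph{exit} if $y\in A$ and $y+kv\notin A$ for all $k\ge1$. By Lemma \ref{lem:proj}, there are at least $|A|\,n^{-1/(d-1)}/d$ exits. Let $h=\lceil n^{0.005}\rceil$. In an environment with law $\PP$, call an exit \emph{useful} if the first $4t$ legs of its ray have the following properties:
\begin{itemize}
\item they do not return to the starting site, and they form a local route;
\item of the sub-routes beginning with legs $h+2,\dots,t-D$, at least $t/2$ belong to $\G$;
\item the legs with index greater than $h$ avoid $A$.
\end{itemize}
Since returns to the starting site are excluded, we may compute under $\bP$, given the first edge. The first two properties are invariant under lattice symmetries for the sets $\G$ that we use, and we assume this of $\G$. The first property fails with probability at most $10^{-4}+(4t)^2t^{-1000}$, by Lemma \ref{lem:switch}, stationarity and \eqref{eq:hyp}. The second fails with probability at most $0.1$, by stationarity and Markov's inequality. The first holds and the third fails with probability at most $2d\cdot n\cdot4t\cdot h^{-890}=o(1)$. Hence each exit is useful with probability at least $1/2$.

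To a useful exit $f$, assign the edge $f'$ by which its ray leaves $A$ for the last time during these $4t$ legs. This edge lies in one of the first $h+1$ legs. Consequently the first $3t$ legs of the ray from $f'$ form a good route which, after its start, avoids $A$. The expected number of directed edges that start in $A$ and have this property is $2d\sum_{y\in A}e(y,A)$.

Given $f'$, we find $f$ by following the trail backwards for at most $h+1$ legs. A directed leg contains at most one exit. So each $f'$ is assigned to at most $h+1$ exits, and
\[
2d\sum_{y\in A}e(y,A)\ge\frac{|A|\,n^{-1/(d-1)}}{2d(h+1)} .
\]
This proves the lemma, since $1000<d\le\log^3n$.
\end{proof}

We also need some control of the number of sites on a route. List its sites, other than the starting one, in the order of their first visits. Cut the list after each mirror, and call the pieces \emph{gaps}; the last gap may be incomplete. The route is \emph{regular} if no gap has more than $\Lambda/p$ sites, and among any $\Lambda$ consecutive complete gaps one has at least $1/(2p)$ sites. Under $\bP$, the gap sizes are read off an i.i.d.\ $\mathsf{Geom}(p)$ sequence. Hence, for $k\le n$,
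\begin{equation}\label{eq:reg}
\bP(\tau\ge k,\ \text{the first $k$ legs are not regular})\le(n+1)\big(e^{1-\Lambda}+2^{-\Lambda}\big)\le n^{-3000}.
\end{equation}

The next lemma will be applied in two settings.
\begin{itemize}
\item[(a)] $\bQ=\bP$, $\ 1\le s\le n^{0.95}+1$, $\ m=\lfloor n/2\rfloor$, and $A_u$ is the union of the legs $1,\dots,u$.
\item[(b)] $\bQ=\bP_t$, $\ m=\lceil n^{0.92}\rceil$, $\ t\le s\le n-m$, and $A_u$ is the union of the legs $s-t+1,\dots,u$.
\end{itemize}
We say that $u\in(s,s+m]$ is an \emph{escape time} if $S_u\notin A_{u-1}$, and the next $3t$ legs form a good route which, after its start, avoids $A_u$. Let $K$ be the event that the first $s+m$ legs exist and form a regular route; in setting (b) we also require this route to be local.

\begin{lemma}[Escape times exist]\label{lem:escape}
Assume \eqref{eq:A}. In both settings,
\[
\bQ\big(K,\ \text{there is no escape time in }(s,s+m]\ \big|\ \F_s\big)\le n^{-3000}.
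\]
\end{lemma}

\begin{proof}
For $u\in(s,s+m]$, let $\chi_u$ be the indicator that $u$ is an escape time. Put
\[
c_u=p\sum_{y\in[S_{u-1},S_u]\setminus A_{u-1}}e\big(y,\,A_{u-1}\cup[S_{u-1},y]\big),
\]
with $c_u=0$ if leg $u$ does not exist. When leg $u$ reaches a site outside $A_{u-1}$, it stops there with probability $p$. Hence, by (M2),
\begin{equation}\label{eq:comp}
\bE_{\bQ}(\chi_u\mid\F_{u-1})\ge\bE_{\bQ}(c_u\mid\F_{u-1}).
\end{equation}

Suppose that $K$ occurs, and let $A=A_{s+m}$. Put $\ell=s$ in setting (a), and $\ell=2t$ in setting (b). The sites in the sum defining $c_u$ are visited for the first time; in setting (b) this follows from locality. They belong to a single gap, so $c_u\le\Lambda$. Apart from the origin, each site of $A_s$ was first visited during the last $\ell$ legs up to time $s$. Thus $p|A_s|\le\ell\Lambda+1$.

On the other hand, there are at least $m/d$ distinct mirrors among $S_{s+1},\dots,S_{s+m}$, and at most $\ell+1$ of them were found by time $s$. Regularity now gives $p|A|\ge m\,n^{-o(1)}$. By Lemma \ref{lem:cap} and the monotonicity of $e$,
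\begin{equation}\label{eq:sumc}
\sum_uc_u\ge p\sum_{y\in A\setminus A_s}e(y,A)\ge p\big(n^{-0.01}|A|-|A_s|\big)\ge m\,n^{-0.01-o(1)} .
\end{equation}

Let $\tilde c_u=\min(c_u/\Lambda,1)$. By \eqref{eq:comp}, the variable $(1-\chi_u)(1+\tilde c_u)\le1-\chi_u+\tilde c_u$ has conditional mean at most $1$ given $\F_{u-1}$. It is also $\F_{u+3t}$-measurable. So its product over the $u$ in one residue class modulo $3t+1$ has conditional mean at most $1$ given $\F_s$.

On $K$, by \eqref{eq:sumc}, one of the classes has $\sum\tilde c_u\ge n^{0.005}$. If there is no escape time, the product over this class is at least $2^{n^{0.005}}$. Markov's inequality and a union bound over the classes finish the proof.
\end{proof}

\subsection{Anti-concentration for local routes}

We can now carry out the conditioning argument of \cite{EV}.

\begin{lemma}[Local routes spread out]\label{lem:local}
Assume \eqref{eq:A}. For $n^{0.95}\le L\le n$ and $z\in\Z^d$,
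\[
\bP\big(\tau\ge L,\ \text{the first $L$ legs form a local route},\ \ham(S_L,z)\le2\big)\le n^{-2000}.
\]
\end{lemma}

\begin{proof}
By \eqref{eq:reg} we may add the requirement that the route is regular. By (M1) we may then replace $\bP$ by $\bP_t$. Say that a route has a switch \emph{at $u$} if its legs $u-t+1,\dots,u+D+t$ exist and form a switch.

\smallskip
\noindent\underline{STEP ONE}: Apply Lemma \ref{lem:escape} in setting (b), with $\G$ the set of switches, to
\[
s=t+j(m+3t),\qquad0\le j<N:=\Big\lfloor\frac{L-t}{m+3t}\Big\rfloor .
\]
Note that $N\ge n^{0.03}/2$. Apart from a set of probability $n^{-2999}$, a regular local route has an escape time in each of these $N$ windows. The corresponding good routes occupy disjoint ranges of indices, so there are at least $Nt/2$ switches. Some residue class modulo $2t$ contains at least $N/4$ of them.

\smallskip
\noindent\underline{STEP TWO}: Fix a residue class. Consider all routes of $L$ legs, local or not, and for each of them let $U$ be the set of positions in this class at which it has a switch. Change the signs of some of the middle increments of the switch at $u\in U$.

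This does not change $U$. Indeed, a variant of a switch is a switch, and the legs which decide the status of any other position of the class are merely translated.

It does not change the $\bP_t$-probability of the route either. The first $u$ legs are untouched. A middle leg of length $l$ meets no remembered site other than its starting point, so it contributes the factor $p(1-p)^{l-1}/(2d-1)$ whatever its sign. Each later leg meets no remembered site from before $S_{u+D}$, so its factor depends only on the part of the route after $S_{u+D}$. This part is merely translated.

Consequently, if we condition on $U$ and on all the data of the route except these $D|U|$ signs, the signs are independent and symmetric.

\smallskip
\noindent\underline{STEP THREE}: If $|U|\ge N/4$, then by Lemma \ref{lem:cos} the conditional probability of $\ham(S_L,z)\le2$ is at most $d^2(N/4)^{-(D-2)/2}$. Summing over the $2t$ classes, we bound the probability in the lemma by
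\[
n^{-3000}+n^{-2999}+2t\,d^2\big(n^{0.03}/8\big)^{-(D-2)/2}\le n^{-2000}.\qedhere
\]
\end{proof}

\subsection{Closed rays and the induction}

It remains to deal with routes that are not local. Such a route contains a long loop, and the probability of this loop alone is too large to reproduce the bound on $\rho_n$. However, a closed ray may be started at the loop. It must then pay a second time, in order to come back.

\begin{lemma}[Closing is unlikely]\label{lem:close}
Assume \eqref{eq:A}. Then $q_n\le n^{-890}$ and $\bP(\tau=n)\le n^{-1690}$.
\end{lemma}

\begin{proof}
Suppose that $\tau\ge n$ and that the first $n$ legs are not local. Choose two legs $i$ and $i+L$ among them which meet, with $L\ge t$ as small as possible. Then the legs $i,\dots,i+L-1$ form a local route, and $\ham(S_{i-1},S_{i+L-1})\le2$. By stationarity and Lemma \ref{lem:local}, the case $L\ge n^{0.95}$ has probability at most $n^{-1998}$. By stationarity and \eqref{eq:hyp}, the case $L<n^{0.95}$ has probability at most $n^2t^{-1000}\le n^{-898}$. Together with Lemma \ref{lem:local} for $L=n$, this gives $q_n\le n^{-890}$.

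If $\tau=n$, then leg $n$ meets leg $1$, so the route is not local. Since $\tau$ is invariant under the shift, the same dichotomy yields
\begin{equation}\label{eq:reroot}
\bP(\tau=n)\le n^{-1998}+n\sum_{t\le L<n^{0.95}}\bP(\tau=n,\ \text{leg $L+1$ meets leg }1).
\end{equation}
Fix $L$, and consider setting (a) with $s=L+1$. Suppose that $u$ is an escape time and $\tau=n$. Since $S_n=S_0$, the ray returns to $A_u$. Its first return takes place during leg $u+j+1$ for some $j\in[3t,n)$. The $j$ legs following $u$ avoid $A_u$ after their start, and $\ham(S_{u+j},S_i)\le2$ for some $1\le i\le u$. By (M2), this has conditional probability at most $2nq_j$ given $\F_u$.

Summing over $u$ and $j$, and using Lemma \ref{lem:escape}, we obtain
\[
\bP(\tau=n,\ \text{the first $s+m$ legs are regular}\mid\F_s)\le n^{-3000}+2n^3t^{-890}\le3n^{-798}.
\]
The event that leg $s$ exists and meets leg $1$ belongs to $\F_s$, and has probability $\rho_s\le n^{-900}$. By \eqref{eq:reg}, each term of the sum in \eqref{eq:reroot} is therefore at most $3n^{-1698}+n^{-3000}$. The claim follows.
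\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:main}]
Let $n\ge n_1$, and assume \eqref{eq:hyp} for all indices in $[n_1,n)$. If $d\ge\log^2n$, then \eqref{eq:hyp} holds for $n$ by the choice of $n_1$. So let $d_0\le d<\log^2n$. Then (A$_k$) holds for every $k\in[n/(2d),n]$, and Lemma \ref{lem:close} gives the bound on $q_n$. If $p<n^{-600}$, the bound on $\rho_n$ follows from Lemma \ref{lem:few}(ii).

Assume now that $p\ge n^{-600}$. We claim that
\begin{equation}\label{eq:surgery}
\rho_n\le\frac{2dn}p\,\bP\Big(\frac n{2d}\le\tau\le n\Big).
\end{equation}
For a directed edge $f$, let $B_f$ be the event that the ray from $f$ returns to its starting site, and passes through exactly $k-1$ mirrors before the first return, for some $k\in[n/(2d),n]$. Passages are counted with multiplicity. This event, and the edge of return, do not depend on the state of the starting site. If that site is a mirror, the edge of return is paired with $f$ with probability $1/(2d-1)$, and then $\tau=k$. Hence
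\[
\PP(B_f)\le2d\,\bP\big(n/(2d)\le\tau\le n\big).
\]

Now take an edge $g$ which starts at a mirror, and whose ray has $\tau\ge n$ and legs $1$ and $n$ meeting at a site $v$. Strictly between these two visits to $v$, the ray passes through at least $n-3$ and at most $n-1$ mirrors. This part of the ray splits into at most $d$ excursions from $v$. The excursion with the most mirrors starts with an edge $f$ for which $B_f$ occurs. Given $f$, there are at most $n$ possibilities for $g$, as we see by following the trail backwards. Comparing the expected numbers, per site, of such edges $g$ and $f$, we get $2dp\,\rho_n\le n\cdot2d\,\PP(B_f)$. This proves \eqref{eq:surgery}.

Finally, by \eqref{eq:surgery} and Lemma \ref{lem:close},
\[
\rho_n\le2d\,n^{602}\Big(\frac n{2d}\Big)^{-1690}=n^{-1088+o(1)}\le n^{-1000}.\qedhere
\]
\end{proof}

\begin{remark}[The role of the exponents]
The numerical values have no significance. Replace $1000$ by a large $r$. Up to bounded corrections, the loop in \eqref{eq:reroot} contributes the exponent $0.9r$ and the return contributes $0.81r$, while inserting a mirror in \eqref{eq:surgery} costs at most $0.6r$. The induction closes because $0.9+0.81-0.6>1$. The complementary range of $p$ is covered by Lemma \ref{lem:few}(ii) because $2\cdot0.6>1$.\hfill$\diamond$
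\end{remark}

\section{Scaling limit of an open ray}\label{sec:scaling}

\begin{theorem}[Invariance principle]\label{thm:clt}
Let $d\ge d_0$ and $p\in(0,1]$, and consider the ray from a given edge under $\PP(\,\cdot\mid\text{the ray is open})$. Extend it to real times by linear interpolation. There is $\sigma=\sigma(d,p)\in(0,\infty)$ such that, as $N\to\infty$, the process $(X_{Ns}/\sqrt N)_{s\ge0}$ converges in law on $C([0,\infty),\mathbb R^d)$ to $\sigma B$, where $B$ is a standard Brownian motion.
\end{theorem}

\begin{proof}
Under $\bP^\infty=\bP(\,\cdot\mid\tau=\infty)$ the increments $Y_k$ are stationary and symmetric. They have all moments, because $|Y_1|$ is $\mathsf{Geom}(p)$ under $\bP$. We first show that their strong mixing coefficients satisfy
\begin{equation}\label{eq:alpha}
\alpha(n)=O(n^{-890}).
\end{equation}
By Proposition \ref{prop:main}, \eqref{eq:A} holds for all large $n$. Let $t=\lceil n^{0.9}\rceil$ and $m=\lceil n^{0.92}\rceil$, as before.

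\smallskip
\noindent\underline{STEP ONE}: Call a route $\eta$ of $t$ legs \emph{relaxed} if it visits its endpoint once, and the local routes of $n$ legs which start there and afterwards avoid $\eta$ have total weight at least $0.9$. The non-local routes of $n$ legs have weight at most $n^2t^{-1000}$. Hence, by the second part of Lemma \ref{lem:switch}, reversal and Markov's inequality, the relaxed routes have total weight at least $0.99$. We take them as our set $\G$.

Run the process $\bP_t$ for $n$ legs. Say that an \emph{exception} occurs if it is killed, or if its route ceases to be regular and local. Fix $s\in[t,n-m-5t]$ and condition on $\F_s$. By Lemma \ref{lem:escape}, with probability $1-o(1)$ either an exception occurs by time $s+m$, or the last $t$ legs are relaxed at some time in $(s,s+m+3t]$. Apply (M2) at the first such time. By stationarity, the last $t$ legs at time $s+m+4t$ are then relaxed with conditional probability at least $0.9-0.01$. Altogether, with probability at least $0.88$, at time $s+m+4t$ either an exception has occurred or the last $t$ legs are relaxed.

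Now take two copies of the process, with arbitrary first $t$ legs, and run them in rounds of $m+5t$ legs. In the first $m+4t$ legs of a round they are independent. If both are then relaxed, (M2) lets us couple their next $t$ increments to be equal with probability at least $0.8$. From then on they can be kept equal. So each round produces an exception or a successful coupling with conditional probability at least $0.76\cdot0.8>0.6$. There are at least $n^{0.07}$ rounds. The probability that there is neither an exception nor a coupling is thus at most $0.4^{\,n^{0.07}}$.

\smallskip
\noindent\underline{STEP TWO}: Let $a\ge t$. Define a killed process, with law $\bH$, by the rule of Section \ref{sub:memory} with the following memory. The first $a$ legs remember everything. The next $n-t$ legs have memory $t$. All later legs remember everything from leg $a+n-2t+1$ onwards.

Let $\Omega$ be the set of infinite routes in which no two legs $i<j$ with $i\le a+n$, $j>a$ and $j-i\ge t$ meet. As in (M1), the measures $\bH$ and $\bP$ agree on $\Omega$. Both give mass $M=\bP(\tau\ge a)\ge1/2$ to the event that $a$ legs exist, and
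\begin{equation}\label{eq:hybrid}
M-\bP(\Omega)\le\sum_{k\ge t}\rho_k+\sum_{L\ge t}(n+L)\rho_{L+1}\le n^{-890}.
\end{equation}
Apply Step One to the $n$ legs $a-t+1,\dots,a+n-t$. By \eqref{eq:hybrid}, stationarity and \eqref{eq:reg}, the $\bH$-probability that $a$ legs exist and an exception occurs is at most $2n^{-890}$.

Let $F$ be an event determined by the increments after time $a+n$, and contained in the event that the route is infinite. With $\eta,\eta'$ ranging over the routes of $a$ legs, the coupling gives
\[
\sum_{\eta,\eta'}w(\eta)w(\eta')\,\big|\bH(F\mid\eta)-\bH(F\mid\eta')\big|\le0.4^{\,n^{0.07}}+4n^{-890}.
\]
Hence $|M\,\bH(E\cap F)-\bH(E)\bH(F)|\le5n^{-890}$ for every set $E$ of routes with $a$ legs. By \eqref{eq:hybrid}, we may replace $\bH/M$ by $\bP^\infty$ at a cost $O(n^{-890})$. This proves \eqref{eq:alpha} for $a\ge t$, and smaller values of $a$ are covered by stationarity.

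\smallskip
\noindent\underline{STEP THREE}: We use the following classical facts \cite{Da,He}. Let $(\xi_k)$ be a centered, stationary real sequence with a finite fourth moment, and with $\sum_kk\,\alpha(k)^{1/2}<\infty$. Then its covariances are $O(\alpha(k)^{1/2})$, so that $\operatorname{Var}(\xi_1+\dots+\xi_k)=v^2k+O(1)$ for some $v\ge0$. If $v>0$, the partial sums satisfy the invariance principle with variance $v^2$.

Apply this to the linear functionals of $Y_k$. By lattice symmetry, the covariance matrix of $S_k$ under $\bP^\infty$ is $(v^2k+O(1))$ times the identity. If $v=0$, then the sequence $(S_k)$ would be tight, contradicting $q_k\to0$. So $v>0$. Tightness of the rescaled paths follows coordinate by coordinate. Their increments are asymptotically Gaussian by the Cram\'er--Wold device, and asymptotically independent by \eqref{eq:alpha}. Hence $S_{\lfloor N\cdot\rfloor}/\sqrt N$ converges to $vB$.

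The sequence $(Y_k)$ is ergodic, so $(|Y_1|+\dots+|Y_k|)/k\to\mu:=\bE^\infty|Y_1|$ almost surely. Also $\max_{k\le N}|Y_k|=o(\sqrt N)$ almost surely. A time change now proves the theorem under $\bP^\infty$, with $\sigma=v/\sqrt\mu$.

Finally, under $\PP$, extend the ray from a given edge backwards to the mirror at which its current leg begins. The increments of the extended ray have, with respect to $\bP$, the density
\[
2dp\,|Y_1|\,\mathbf 1_{\{Y_1\text{ has the given direction}\}} .
\]
By \eqref{eq:alpha}, the rescaled path is asymptotically independent of $Y_1$ under $\bP^\infty$. So this change of measure does not affect the limit.
\end{proof}

\section{Some open problems}\label{sec:open}

\begin{problem}[Lower dimensions]
Do open rays exist for $3\le d<d_0$ and small $p$? Our proof needs two independent rays to avoid each other with high probability, so no version of it can be expected to work for $d\le4$.
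\end{problem}

\begin{problem}[The diffusion constant]
Is $p\mapsto\sigma(d,p)$ decreasing? Is it asymptotic, as $p\to0$, to the corresponding constant for the conservative random walk without reversals?
\end{problem}

\begin{problem}[Lengths of closed rays]
We have shown that $\bP(n\le\tau<\infty)=O(n^{-999})$. Is the true order $n^{1-d/2}$, as it is for the late returns of simple random walk?
\end{problem}

\section{Appendix}

The first lemma below was used in Lemma \ref{lem:cap}. Its point is that the loss depends on the number of legs, but not on their lengths.

\begin{lemma}\label{lem:proj}
Let $d\ge3$, and let $A\subset\Z^d$ be the union of at most $n$ axis-parallel segments. Then at least $|A|\,n^{-1/(d-1)}/d$ axis-parallel lines meet $A$. In particular, $A$ has at least this many exits.
\end{lemma}

\begin{proof}
For some axis $j$, the union $A'$ of the segments parallel to $j$ has at least $|A|/d$ sites. Each slice $F=\{x\in A':x_j=c\}$ has at most $n$ sites. Let $\pi_i$ be the projection along axis $i$. The Loomis--Whitney inequality \cite{LW} states that $\prod_{i\ne j}|\pi_iF|\ge|F|^{d-2}$. So at least $|F|^{1-1/(d-1)}\ge|F|\,n^{-1/(d-1)}$ lines contained in the hyperplane $\{x_j=c\}$ meet $F$. Now sum over $c$. On each line that meets $A$, the last site of $A$ is the start of an exit.
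\end{proof}

The second lemma is a form of the Erd\H{o}s--Littlewood--Offord bound \cite{Er}. We prove it by Fourier inversion, in the manner of \cite{EV}.

\begin{lemma}\label{lem:cos}
Let $g\ge1$ and $V=\sum_{u=1}^g\sum_{k=1}^D\epsilon_{u,k}\,y_{u,k}$, where the $\epsilon_{u,k}$ are independent symmetric signs. Suppose that for each $u$ the vectors $y_{u,1},\dots,y_{u,D}\in\Z^d\setminus\{0\}$ lie along distinct axes. Then, for every $z$, the probability that $\ham(V,z)\le2$ is at most $d^2g^{-(D-2)/2}$.
\end{lemma}

\begin{proof}
The coordinates of $V$ are independent. Suppose that the $i$th one has $m_i\ge1$ terms, with lengths $l_1,\dots,l_{m_i}$. By the inversion formula and H\"older's inequality, it equals $z_i$ with probability at most
\[
\frac1{2\pi}\int_0^{2\pi}\prod_{k=1}^{m_i}|\cos(l_k\theta)|\,d\theta\le\frac1{2\pi}\int_0^{2\pi}|\cos\theta|^{m_i}\,d\theta\le(m_i+1)^{-1/2}.
\]
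The last inequality follows from Wallis' integrals, and the resulting bound is trivially true when $m_i=0$.

We have $m_i\le g$ and $\sum_im_i=Dg$. By the concavity of the logarithm, $m_i+1\ge(g+1)^{m_i/g}$. Hence any $d-2$ prescribed coordinates of $V$ agree with those of $z$ with probability at most $(g+1)^{-(D-2)/2}$. There are at most $d^2$ ways to prescribe them.
\end{proof}

\end{document}
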